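\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\Box$\bigskip}
\newcommand{\nb}{\overline{e}}

\begin{document}

\title{Triangles in graphs of arbitrary order and size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, for every $n$ and every $e$, the exact minimum number of
triangles in a graph of order $n$ and size $e$, together with all extremal
graphs. This solves the Erd\H{o}s--Rademacher problem for triangles, and proves
the triangle case of a 1975 conjecture of Lov\'{a}sz and Simonovits as well as
a stronger conjecture of Liu, Pikhurko and Staden. The proof is elementary and
self-contained.\medskip

\textbf{Keywords: }\textit{number of triangles; Erd\H{o}s--Rademacher problem;
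joint; booksize; Tur\'{a}n graph}
\end{abstract}

\section*{Introduction}

Throughout, $k_r(G)$ is the number of $r$-cliques of a graph $G$, and $t_r(n)$
is the size of the Tur\'{a}n graph $T_r(n)$; other notation is standard, see
\cite{Bol98}. Let $g(n,e)$ be the least number of triangles in a graph of order
$n$ and size $e$.

The natural upper bound for $g(n,e)$ is obtained as follows. Given
$1\leq e\leq\binom n2$, define $\ell\geq2$ by $t_{\ell-1}(n)<e\leq t_\ell(n)$.
Let $a_\ell$ be the least positive integer with
$a_\ell(n-a_\ell)+t_{\ell-1}(n-a_\ell)\geq e$, and let
$a_1\geq\dots\geq a_{\ell-1}$ be the class sizes of $T_{\ell-1}(n-a_\ell)$. Put
$m^*=\sum_{i<j}a_ia_j-e$. The minimality of $\ell$ and $a_\ell$ gives
\begin{equation}
0\leq m^*\leq a_{\ell-1}-a_\ell \label{mstar}
\end{equation}
(see \cite[Section 1]{LPS20}). From the complete $\ell$-partite graph with
classes of sizes $a_1,\dots,a_\ell$, remove $m^*$ edges joining one vertex of
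the last class to the class before it. The resulting graph $G^*(n,e)$ has $e$
edges, and its number of triangles is
\[
h(n,e)=\sum_{i<j<k}a_ia_ja_k-m^*(a_1+\dots+a_{\ell-2}).
\]
The strongest result known so far is due to Liu, Pikhurko and Staden
\cite{LPS20}.\medskip

\emph{For every $\varepsilon>0$ there is $n_0$ such that $g(n,e)=h(n,e)$
whenever $n\geq n_0$ and $e\leq\binom n2-\varepsilon n^2$.}\medskip

The problem of finding $g(n,e)$ goes back to Rademacher in 1941 and to Erd\H{o}s
\cite{Erd55}. Lower bounds were given by Goodman \cite{Goo59}, Moon and Moser
\cite{MoMo62}, Bollob\'{a}s \cite{Bol76} and Fisher \cite{Fis89}. Lov\'{a}sz and
Simonovits \cite{LoSi76,LoSi83} conjectured the exact answer, for cliques of any
fixed order, all large $n$ and all $e$, and proved it when $e$ is slightly
above a Tur\'{a}n number. Razborov \cite{Raz08} found $g(n,e)$ up to $o(n^3)$.
His theorem was extended to larger cliques by Nikiforov \cite{Nik11} and Reiher
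\cite{Rei16}, and recently to prescribed clique densities in
\cite{LLZ26,MWZ26}. The 144-page paper \cite{LPS20} builds on Razborov's theorem
and on the stability theorem of Pikhurko and Razborov \cite{PiRa17}; such tools
do not reach small $n$ or edge densities tending to $1$. Here we remove both
restrictions.

\begin{theorem}
\label{th1} If $1\leq e\leq\binom n2$, then $g(n,e)=h(n,e)$.
\end{theorem}

\begin{theorem}
\label{th2} Let $1\leq e\leq\binom n2$, and let $G$ be a graph of order $n$ and
size $e$ with exactly $h(n,e)$ triangles. Then one of the following holds.

(i) $G$ is obtained from a complete $(\ell-1)$-partite graph by adding the edges
of a triangle-free graph.

(ii) $G$ is $\ell$-partite with classes $A_1,\dots,A_\ell$, of which $A_\ell$ is
a smallest one. The first $\ell-1$ classes are completely joined to each other,
and every vertex of $A_\ell$ is completely joined to all but at most one of
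them.
\end{theorem}

Theorem \ref{th1} is the Lov\'{a}sz--Simonovits conjecture for triangles. The
graphs of the forms (i) and (ii) with exactly $h(n,e)$ triangles are listed in
\cite[Section 1]{LPS20}, as the families $\mathcal H_0^*(n,e)$ and
$\mathcal H_2^*(n,e)$. It is conjectured there that, for all $n$ and $e$, these
are precisely the extremal graphs. Our two theorems prove that conjecture.

The proof bears some resemblance to the work of Bollob\'{a}s and Nikiforov
\cite{BoNi11} on joints, that is, on cliques sharing an edge. They turn an upper
bound on the size of joints into structural information by counting cliques,
and then show that exceptional vertices cannot be afforded. In a minimal
counterexample to Theorem \ref{th1}, too, no edge lies in many triangles. We
exploit this bound through an exact count, Lemma \ref{le3}, in place of the
Moon--Moser inequality, and through a maximum principle, Lemma \ref{le4}, in
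place of a stability theorem.

Some ingredients are borrowed. Perturbing a minimal counterexample
and applying induction to neighbourhoods is the strategy of Razborov
\cite{Raz08}, and worst counterexamples are used in \cite{LPS20}. The operation
behind Lemma \ref{le3} is the symmetrization of Zykov \cite{Zyk49}, in the form
used by Erd\H{o}s \cite{Erd70}.

\section*{Preliminary results}

It is convenient to work with complements. From now on $H$ is a graph with
vertex set $V$, order $n\geq0$ and size $m$. Adjacency, degrees $d(v)$, and open
and closed neighbourhoods $N(v)$, $N[v]$ refer to $H$. We write $\nb(X)$ for the
number of nonadjacent pairs in $X$, and $\nb(X,Y)$ for the number of such pairs
between disjoint sets $X$ and $Y$. Binomial coefficients are read as
polynomials, and $t_+=\max(t,0)$. This section contains one known fact and four
lemmas, whose proofs are postponed to the next section.

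The fact is Goodman's count \cite{Goo59}, which follows by inclusion and
exclusion.

\begin{fact}
\label{good} Let $f(H)=\sum_v\binom{d(v)}2-k_3(H)$. Then
\[
k_3(\overline H)=\binom n3-(n-2)m+f(H).
\]
\end{fact}

Fix an integer $a\geq1$, put $M=\binom{a+1}2$, and call $K_a$ and $K_{a+1}$ the
\emph{standard cliques}. The function
$\theta(x)=\sum_{i\geq2}\big(x-\binom i2\big)_+$ is convex and nondecreasing,
and for $i\geq1$,
\begin{equation}
\theta(x)=2\binom i3+(i-1)\left(x-\binom i2\right)\quad\text{if }
\binom i2\leq x\leq\binom{i+1}2. \label{theta}
\end{equation}
For any graph $H$ and any integer $\ell$, define the integers
\begin{align*}
x=x(H,\ell)&=m-an+\ell M,\\
D(H,\ell)&=f(H)-2(a-1)m+a(a-1)n-2\ell\binom{a+1}3+\theta(x).
\end{align*}
Theorem \ref{th1} will follow from the inequality $D\geq0$.

When $0\leq x<M$, we define integers $u,j,b$ by
\[
x=\binom u2+j,\qquad 0\leq j<u\leq a,\qquad b=a+1-u,
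\]
and for distinct nonadjacent vertices $v,v'$ we put
\[
s(vv')=|N[v]\cup N[v']|-(a+b+1).
\]
The edge $vv'$ of $\overline H$ lies in $\mu-s(vv')$ triangles, where
$\mu=n-a-b-1$. Hence $s\geq0$ says that $\overline H$ has no joint of more than
$\mu$ triangles.

For $S\subseteq V$, let $p=\nb(S)$, let $q$ be the number of edges between $S$
and $V\setminus S$, and put
\[
w=a+1-|S|,\qquad z=|S|-b=u-w,\qquad \gamma=a+1-z,
\]
\[
y=j+wz+p-q.
\]
Let $\sigma$ be the sum of $s(vv')$ over the nonadjacent pairs in $S$, plus the
number of independent triples in $S$. We write $y(S)$ and $z(S)$ when the set
has to be named, and $p_v,q_v,w_v,z_v,y_v$ for the parameters of the set $N[v]$.
Note that $p_v$, $q_v$ and $w_v=a-d(v)$ make sense for every value of $x$.

\begin{lemma}
\label{le1} (i) The function $D$ is bounded below, and $D(H,\ell)\geq0$ unless
$0<x<M$. If $D(H,\ell)=0$ and $x\in\{0,M\}$, then $H$ is a disjoint union of
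$\ell-x/M$ standard cliques.

(ii) Adding a standard clique as a new component, and raising $\ell$ by $1$,
changes neither $x$ nor $D$.

(iii) If $0\leq x<M$ and $v,v'$ are nonadjacent, then
\[
D(H+vv',\ell)-D(H,\ell)=s(vv')+1.
\]

(iv) For every vertex $v$,
\[
D(H,\ell)-D(H-v,\ell)=w_v(w_v-1)+q_v-p_v+\theta(x)-\theta(x+w_v).
\]
\end{lemma}

The next lemma compares $S$ with nearby sets. Let $\partial S$ be the set of
vertices outside $S$ with a neighbour in $S$. For $c\notin S$ and $v\in S$, put
\[
s_c=|N[c]\setminus S|-\gamma,\qquad O_v=N[v]\setminus S,\qquad
F_v=S\setminus N[v],
\]
\[
\sigma_v=\sum_{v'\in F_v}s(vv')+\nb(F_v),\qquad
\delta_v=\sum_{c\in O_v}s_c+\nb(O_v).
\]

\begin{lemma}
\label{le2} Let $0\leq x<M$ and $S\subseteq V$. Then
\begin{equation}
\sum_{v\in S}z_v=|S|z+q-2p=az+z+j-y-p. \label{sumz}
\end{equation}
If $X\subseteq S$ and $Y\subseteq V\setminus S$, then
\begin{equation}
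y\big((S\setminus X)\cup Y\big)=y-\sum_{c\in Y}s_c
-\sum_{v\in X}(\gamma-|O_v|)-\nb(X)-\nb(Y)+\nb(X,Y). \label{swap}
\end{equation}
If $v\in S$ and $v'\in F_v$, then
\begin{equation}
|O_v\cup O_{v'}|=\gamma+s(vv')+|F_v\cap F_{v'}|. \label{pair}
\end{equation}
Finally, for every $v\in S$,
\begin{equation}
y_v-y=\sigma_v-\delta_v. \label{diff}
\end{equation}
\end{lemma}

Our main identity gives the effect of deleting a set of vertices.

\begin{lemma}
\label{le3} Let $0\leq x<M$, and let $S\subseteq V$ satisfy $z\geq0$. Then
$x(H-S,\ell-1)=\binom z2+y$ and
\[
D(H,\ell)-D(H-S,\ell-1)=ay+j+\sigma-\kappa-\sum_{v\in S}y_v,
\]
where $\kappa=\theta\big(\binom z2+y\big)-2\binom z3-(z-1)y$.
\end{lemma}

By (\ref{theta}), we have $\kappa=0$ if $0\leq y\leq z$, and
\begin{equation}
\kappa=\sum_{i\geq1}\left(y-iz-\binom i2\right)_+\quad
\text{if }z\geq1\text{ and }y\geq0. \label{kappa}
\end{equation}

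The last lemma is the heart of the paper. It says that in a minimizer with small
joints some set can be deleted at no cost.

\begin{lemma}
\label{le4} Let $(H,\ell)$ minimize $D$ over all graphs and all integers, and
let $0<x<M$. Suppose that no component of $H$ is a standard clique, and that
$s(vv')\geq0$ for every nonadjacent pair. Then $j=0$, and there is a nonempty
set $S$ with $D(H-S,\ell-1)=D(H,\ell)$ such that one of the following holds:

(i) $S$ spans a component isomorphic to $K_b$;

(ii) $|S|=a+b+1$, $q=y=0$, and $S$ contains no independent triple;

(iii) $|S|=a$, $1\leq y\leq u-2$, and $s_c=0$ for all $c\in\partial S$.
\end{lemma}

\section*{Proofs}

We take the four lemmas in order, and then deduce the two theorems.\medskip

\begin{proof}[Proof of Lemma \ref{le1}]
Let $P$ be the number of induced paths of order $3$ in $H$. From
$\sum_v\binom{d(v)}2=P+3k_3(H)$ we get $3f(H)=P+\sum_vd(v)(d(v)-1)$, and so
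\begin{equation}
3D(H,\ell)=\Phi(H)-\psi(x), \label{phi}
\end{equation}
where
\[
\Phi(H)=P+\sum_vw_v(w_v-1),\qquad \psi(x)=2(a-1)x-3\theta(x).
\]
Clearly $\Phi(H)\geq0$, with equality exactly when all components are standard
cliques. The function $\psi$ is concave and vanishes at $0$ and $M$. Also, a
standard clique contributes $-M$ to $m-an$. This proves (i) and (ii).

Adding the edge $vv'$ raises $f$ by $|N(v)\cup N(v')|=s(vv')+a+b-1$, and raises
$\theta(x)$ by $u-1=a-b$. This gives (iii).

Let $d=d(v)$. The set $N(v)$ spans $\binom d2-p_v$ edges, so
$f(H)-f(H-v)=d(d-1)-p_v+q_v$. Since $x(H-v,\ell)=x+w_v$ and
\[
d(d-1)-2(a-1)d+a(a-1)=w_v(w_v-1),
\]
we obtain (iv).
\end{proof}

\begin{proof}[Proof of Lemma \ref{le2}]
Summing $z_v=z+|O_v|-|F_v|$ over $S$ gives (\ref{sumz}).

For $B\subseteq V$, put $\pi(B)=\mu|B|-\nb(B)$. Take $B=V\setminus S$, so that
$|B|=\mu+\gamma$. A vertex $c\in B$ is nonadjacent to $\mu-s_c$ other vertices
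of $B$. Hence moving $c$ into $S$ changes $\pi(B)$ by $-s_c$. The same move
changes $wz$ by $w-z-1$ and $p-q$ by $|S|-|N(c)\setminus S|$, so it also changes
$y$ by $-s_c$. Therefore
\begin{equation}
y(S)-\pi(V\setminus S)\ \text{ does not depend on }S. \label{const}
\end{equation}
A vertex $v\in S$ is nonadjacent to $\mu+\gamma-|O_v|$ vertices of $B$, and
(\ref{swap}) follows by counting the nonadjacent pairs in $(B\setminus Y)\cup X$.

Identity (\ref{pair}) follows from $|S|+\gamma=a+b+1$ and
\[
|N[v]\cup N[v']|=|S|-|F_v\cap F_{v'}|+|O_v\cup O_{v'}|.
\]
Finally, apply (\ref{swap}) with $X=F_v$ and $Y=O_v$. As
$\nb(F_v,O_v)=\sum_{v'\in F_v}|O_v\setminus O_{v'}|$, we get
\[
y_v-y=\sum_{v'\in F_v}\big(|O_v\cup O_{v'}|-\gamma\big)-\nb(F_v)-\delta_v.
\]
Now (\ref{pair}) and $\sum_{v'\in F_v}|F_v\cap F_{v'}|=2\nb(F_v)$ give
(\ref{diff}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{le3}]
Obtain $H'$ from $H$ by adding the $p$ missing edges in $S$ and deleting the $q$
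edges that leave $S$. Write $G$ and $G'$ for the complements of $H$ and $H'$. By
inclusion and exclusion, the numbers of edges and of triangles of $G$ meeting
$S$ are
\[
\sum_{v\in S}|V\setminus N[v]|-p\qquad\text{and}\qquad
\sum_{v\in S}\nb(V\setminus N[v])-\mu p+\sigma.
\]
Thus they contribute $\sum_{v\in S}\pi(V\setminus N[v])-\sigma$ to
$\mu e(G)-k_3(G)$. The corresponding contribution in $G'$ is
$|S|\pi(V\setminus S)$, and $G-S=G'-S$. By (\ref{const}),
\[
\mu\big(e(G')-e(G)\big)+k_3(G)-k_3(G')=\sum_{v\in S}(y-y_v)+\sigma.
\]
Since $e(G')-e(G)=q-p$, Fact \ref{good} turns this into
\[
f(H)-f(H')=\sum_{v\in S}(y-y_v)+\sigma+(a+b-1)(q-p).
\]
Writing $x'=x(H',\ell)=x+p-q$, we find that
\[
D(H,\ell)-D(H',\ell)=\sum_{v\in S}(y-y_v)+\sigma-(u-2)(q-p)+\theta(x)-\theta(x').
\]

Next, $S$ is a complete component of $H'$, of order $a+1-w$. Hence
\[
x'':=x(H-S,\ell-1)=x'-\binom w2=\binom z2+y.
\]
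This component contributes $|S|w(w-1)=2(a-1)\binom w2-6\binom w3$ to $\Phi$, so
by (\ref{phi}),
\[
D(H',\ell)-D(H-S,\ell-1)=\theta(x')-\theta(x'')-2\binom w3.
\]
Add the two expressions for the differences of $D$, and substitute
$q-p=wz+j-y$ and
\[
\theta(x)=2\binom u3+(u-1)j=2\binom w3+2\binom z3+(u-2)wz+(u-1)j.
\]
The result is
\[
(|S|+u-2)y+j+\sigma+2\binom z3-\theta(x'')-\sum_{v\in S}y_v.
\]
As $|S|+u-2=a+z-1$, this is the required expression.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le4}]
Note that $u\geq2$. The assumption $s\geq0$ implies that, for every $S$,
\begin{equation}
0\leq\sigma_v\leq\sigma\quad(v\in S),\qquad \sum_{v\in S}\sigma_v\leq3\sigma.
\label{sig}
\end{equation}
We begin with four consequences of minimality.

First, by Lemma \ref{le3}, every set $S$ with $z\geq0$ satisfies
\begin{equation}
\sum_{v\in S}y_v\geq ay+j+\sigma-\kappa, \label{main}
\end{equation}
with equality exactly when $D(H-S,\ell-1)=D(H,\ell)$.

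Second, add a component $K_a$, raise $\ell$ by $1$, and join a vertex $v$ of $H$
to one of the new vertices. By Lemma \ref{le1}(ii) and (iii), this changes $D$
by $z_v$. Hence $z_v\geq0$ for all $v$.

Third, we have
\begin{equation}
y\leq2z\quad\text{whenever }0\leq z\leq u-1. \label{two}
\end{equation}
Indeed, here $1\leq w\leq u$. Add a new vertex with neighbourhood $S$. Applying
Lemma \ref{le1}(iv) to this vertex, and then (\ref{theta}), we get
\[
(w-1)(w-2)+q-p\geq\theta(x)-\theta(x-w+1)\geq(u-1)(w-1)-(u-1-j),
\]
which rearranges to (\ref{two}).

Fourth, some vertex has $y_v\geq0$. To see this, note that $\sum_vp_v=P$ and
$\sum_vq_v=2P$, so there is a vertex $v$ with $q_v\geq p_v$. By Lemma
\ref{le1}(iv),
\[
w_v(w_v-1)+q_v-p_v\leq\theta(x+w_v)-\theta(x).
\]
As $\theta$ is nondecreasing, $w_v\geq0$. Since also $w_v\leq u$, the right-hand
side is at most $(u-1)w_v+j$, and $y_v\geq0$ follows.\medskip

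Suppose now that $y\leq0$ for all sets with $z\geq0$. By the fourth observation
there is a set with $z\geq0$ and $y=0$; let $S$ be a largest one. Then
$s_c\geq1$ for all $c\notin S$, by (\ref{swap}). Inequality (\ref{main}) reads
$0\geq\sum_{v\in S}y_v\geq j+\sigma$. Thus it is an equality, $j=\sigma=0$, and
$y_v=0$ on $S$. By (\ref{diff}), all $\delta_v$ vanish, so $q=0$ and $p=-wz$. If
$p=0$, then $S$ is a complete component. It is not $K_{a+1}$, so $z=0$ and (i)
holds. If $p>0$, then (\ref{pair}) gives $\gamma=0$, and (ii) holds.

Therefore, in view of (\ref{two}), we may assume that
\[
\beta=\max\{y(S)/z(S):z(S)\geq1\}
\]
is positive, and then
\begin{equation}
y(S')\leq\beta z(S')\quad\text{for every set $S'$ with }z(S')\geq0. \label{bar}
\end{equation}
In particular, $y_v\leq\beta z_v$ for all $v$. Fix a set $S$ with $z\geq1$ and
$y=\beta z$, and put
\[
\rho=y-j,\qquad \Delta=\sum_{v\in S}(y_v-y).
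\]
Then $p-q=\rho-wz$. Combining (\ref{sumz}), (\ref{main}) and (\ref{bar}), we get
\begin{equation}
\beta p+\sigma\leq(1-\beta)\rho+\kappa. \label{star}
\end{equation}
The rest of the argument is divided into three claims.\medskip

\textbf{Claim 1.} $\beta<1$.\medskip

\textbf{Claim 2.} $w\geq1$.\medskip

\textbf{Claim 3.} $\Delta\leq0$.\medskip

Let us see what these claims give. By Claim 1, $0<y<z$ and $\kappa=0$. So
(\ref{star}) and (\ref{main}) become
\begin{align}
\beta p+\sigma&\leq(1-\beta)\rho, \label{small}\\
\Delta&\geq(w-1)y+j+\sigma; \label{delta}
\end{align}
in particular, $0\leq\rho\leq y$. Apply (\ref{swap}) and (\ref{bar}) to
$S\cup\{c\}$ and to $S\setminus\{v\}$. We find that $s_c\geq-\beta$ and
$\gamma-|O_v|\geq\beta$. These quantities are integers, so
\begin{equation}
s_c\geq0\quad(c\notin S),\qquad |O_v|\leq\gamma-1\ \text{ and }\
\delta_v\geq0\quad(v\in S). \label{local}
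\end{equation}
We shall use (\ref{small})--(\ref{local}) in the proofs of Claims 2 and 3.

Given these two claims, (\ref{delta}) forces $w=1$ and $j=\sigma=\Delta=0$, so
(\ref{main}) is an equality. By (\ref{diff}), all $\delta_v$ vanish, and hence
$s_c=0$ on $\partial S$. As $0<y<z=u-1$, alternative (iii) holds. So the lemma
follows from the three claims.\medskip

\textbf{Proof of Claim 1.} Suppose first that $\beta>2$. By (\ref{two}), we have
$z\geq u>j$ and $w\leq0$. Hence $p\geq\rho>(\beta-1)z$, and (\ref{star}) gives
\[
\kappa\geq(2\beta-1)\rho>\beta(\beta-1)z.
\]
But the sum in (\ref{kappa}) has fewer than $\beta$ nonzero terms, each at most
$(\beta-1)z$, a contradiction.

Suppose next that $1\leq\beta\leq2$, and let $\alpha\geq0$ be the maximum of
$y-z$ over the sets with $z\geq1$. For the rest of this claim only, let $S$ be a
largest set with $z\geq1$ and $y-z=\alpha$. Then $\alpha\leq z$, so
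$\kappa=\alpha$ by (\ref{kappa}). The choice of $S$ and (\ref{swap}) give
$s_c\geq0$ for $c\notin S$. Every vertex satisfies $y_v\leq z_v+\alpha$; when
$z_v=0$, this follows from (\ref{two}). Hence (\ref{sumz}) and (\ref{main}) give
\[
p+\sigma\leq(1-w)\alpha,
\]
with equality only if $y_v=z_v+\alpha$ for all $v\in S$.

If $w\leq0$, then $z>j$ and
\[
p\geq y-j-wz=\alpha+(z-j)-wz>(1-w)\alpha,
\]
which is impossible. Therefore $w\geq1$ and $p=\sigma=(1-w)\alpha=0$. Thus
$y_v-y=z_v-z=|O_v|$ for $v\in S$, whereas (\ref{diff}) gives
$y_v-y=-\delta_v\leq0$. It follows that $q=0$, and so $\alpha=j+(w-1)z$. Together
with $(w-1)\alpha=0$, this forces $w=1$. Hence $S$ spans a component $K_a$,
contrary to assumption. \hfill$\square$\medskip

\textbf{Proof of Claim 2.} If $w\leq-1$, then $p\geq z$, so
$\beta p\geq y>(1-\beta)\rho$, contradicting (\ref{small}).

Suppose that $w=0$. Then
\[
|S|=u+b,\qquad z=u,\qquad \gamma=b,\qquad p=q+\rho.
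\]
If $\rho=0$, then $p=q=0$ by (\ref{small}), and $S$ spans a component $K_{a+1}$.
So $\rho\geq1$. Rewrite (\ref{small}) as
\begin{equation}
\beta(q+2\rho)+\sigma\leq\rho. \label{half}
\end{equation}
This shows that $\beta\leq1/2$. Dividing by $\beta$ and using $\rho\leq\beta u$,
we get $q+2\rho+2\sigma\leq u$. Put $Q=\sum_{v\in S}\delta_v$. By (\ref{diff}),
(\ref{sig}) and (\ref{delta}), we have $Q\leq3\sigma-\Delta\leq2\sigma+\rho$.
Consequently,
\begin{equation}
q+Q<u. \label{qQ}
\end{equation}
Note also that
\begin{equation}
Q\geq\sum_{c\in\partial S}|N(c)\cap S|\,s_c. \label{Q}
\end{equation}

The set $\partial S$ is a clique. Indeed, for distinct $c,c'\in\partial S$,
\[
|N[c]\cup N[c']|\leq q+2b+s_c+s_{c'}\leq q+Q+2b<a+b+1,
\]
so if they were nonadjacent we would have $s(cc')<0$.

Next we show that $|\partial S|\leq b$. Otherwise, take
$Y\subseteq\partial S$ with $|Y|=b+1$, and let $X=\{v\in S:O_v=\emptyset\}$.
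Then $|X|\geq u+b-q>b$, and $\nb(X)=0$ by (\ref{pair}). The set
$S'=(S\setminus X)\cup Y$ satisfies $1\leq z(S')\leq u$. Hence (\ref{bar}) and
(\ref{swap}) give
\[
y\geq y(S')=y-\sum_{c\in Y}s_c-b|X|+(b+1)|X|\geq y-Q+|X|.
\]
Thus $Q\geq|X|>u-q$, contradicting (\ref{qQ}).

Since $p>0$, there is a nonadjacent pair in $S$. By (\ref{pair}), we have
$|\partial S|=b$, and every such pair $vv'$ satisfies
\[
O_v\cup O_{v'}=\partial S,\qquad s(vv')=0,\qquad F_v\cap F_{v'}=\emptyset.
\]
It follows that $\sigma=0$ and $Q\leq\rho\leq y$. Also $q>0$, so $\beta<1/2$ by
(\ref{half}).

Choose $c\in\partial S$ with $s_c$ largest, and let $R=N(c)\cap S$. Every
nonadjacent pair in $S$ meets $R$. Suppose that $R=\{v\}$. Then $|F_v|=p$, and
$O_{v'}\neq\emptyset$ for all $v'\in F_v$, because $|O_v|\leq b-1$. This gives
$q\geq p$, which is false. Hence $2\leq|R|\leq q<u$.

Apply (\ref{swap}) with $X=S\setminus R$ and $Y=\partial S$. Here
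$\nb(X)=\nb(Y)=0$ and $\nb(X,Y)=\sum_{v\in X}(b-|O_v|)$. As
$z(R\cup\partial S)=|R|$, inequality (\ref{bar}) yields
\[
\sum_{c'\in\partial S}s_{c'}=y-y(R\cup\partial S)\geq y-\beta|R|>0.
\]
In particular, $s_c\geq1$, and (\ref{Q}) gives
\[
Q\geq\sum_{c'\in\partial S}s_{c'}+|R|-1\geq y-1+(1-\beta)|R|>y.
\]
This contradicts $Q\leq y$. \hfill$\square$\medskip

\textbf{Proof of Claim 3.} Suppose that $\Delta>0$. By (\ref{diff}), (\ref{sig})
and (\ref{local}), we have $\Delta\leq3\sigma$, so (\ref{delta}) gives
$2\Delta\geq3(w-1)y+3j$. On the other hand, by (\ref{sumz}) and (\ref{bar}),
\[
\Delta\leq\beta(q-2p)=\beta(wz-\rho-p)\leq wy-\beta\rho.
\]
Hence $(3-w)y\geq2\beta\rho+3j$. Since $y=\rho+j>0$, we see that $w\leq2$, and
that $\beta\leq1/2$ if $w=2$. In either case, $\beta w\leq1$.

Choose $v\in S$ with $y_v\geq y+1$. By (\ref{diff}), we have
$\delta_v<\sigma_v\leq\sigma$ and $F_v\neq\emptyset$. We shall show that
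(\ref{main}) fails for the set $N[v]=(S\setminus F_v)\cup O_v$.

A vertex $c\notin S$ has $z_c=|N(c)\cap S|+w+s_c$, so
\[
\sum_{c\in O_v}z_c\leq q+w|O_v|+\sigma.
\]
Every $v'\in F_v$ has $z_{v'}\geq\max(0,z-p)$, so
$\sum_{v'\in F_v}z_{v'}\geq z-p$. Using (\ref{sumz}) and $q=p+wz-\rho$, we obtain
\[
\sum_{v'\in N[v]}z_{v'}\leq az+wz-2\rho+p+\sigma+w|O_v|.
\]
Multiply by $\beta$, and apply (\ref{bar}), (\ref{small}) and
$\beta w|O_v|\leq\gamma-1=a-z$. This gives
\[
\sum_{v'\in N[v]}y_{v'}\leq ay+wy+(1-3\beta)\rho+a-z.
\]
Since $0<y_v\leq z_v$, the set $N[v]$ has $\kappa=0$. So, by (\ref{main}), the
left-hand side is at least $a(y+1)+j$. Therefore
\[
z+j\leq wy+(1-3\beta)\rho.
\]
If $\beta<1/3$, the right-hand side is at most $3y<z$, a contradiction. If
$\beta\geq1/3$, it is at most $\beta wz\leq z$. Equality must then hold
throughout, so $j=0$, $\beta=1/2$ and $\rho=0$. This contradicts $y>0$, and
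completes the proof of Claim 3 and of the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We first show that $D\geq0$ for every $a\geq1$. The function $D$ is
integer-valued and bounded below, so it attains its minimum. Suppose that this
minimum is negative. Among the minimizers $(H,\ell)$, choose one with $n$
smallest and, subject to this, with $m$ largest. By Lemma \ref{le1}(i)--(iii),
we have $0<x<M$, no component of $H$ is a standard clique, and $s(vv')\geq0$ for
every nonadjacent pair. Lemma \ref{le4} now provides a minimizer with fewer
vertices, a contradiction.

Given $n$ and $e$, let $\ell$, $a_1,\dots,a_\ell$ and $m^*$ be as in the
Introduction, and take $a=a_{\ell-1}$, $b=a_\ell$ and $u=a+1-b$. The complement
$H^*$ of $G^*(n,e)$ consists of $\ell-1$ standard cliques, a clique $K_b$, and
$m^*$ edges from one vertex of $K_b$ to a clique $K_a$. By (\ref{mstar}),
$m^*\leq u-1$. We have $x(K_b,1)=\binom u2$ and
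\[
\Phi(K_b)=bu(u-1)=\psi\left(\binom u2\right),
\]
so $D(K_b,1)=0$. Adding the standard cliques does not change $D$. Nor does
adding the $m^*$ edges one at a time, since each of them joins a pair with
$s=-1$. Hence $D(H^*,\ell)=0$ and $0\leq x(H^*,\ell)<M$.

If $G$ is any graph of order $n$ and size $e$, then Fact \ref{good} gives
\begin{equation}
k_3(G)-h(n,e)=D(\overline G,\ell)-D(H^*,\ell)=D(\overline G,\ell)\geq0,
\label{final}
\end{equation}
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
For $1\leq b\leq a$, $u=a+1-b$ and $0\leq i\leq u$, we distinguish three types
of pairs $(H,\ell)$. The third is defined only for $b=1$.\medskip

\emph{Type $A(b,i)$.} The graph $H$ is the disjoint union of $\ell-2$ standard
cliques and one piece of order $a+b$, whose complement is triangle-free and has
$ab-i$ edges.\smallskip

\emph{Type $B(b,i)$.} The graph $H$ is obtained from the disjoint union of
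$\ell-1$ standard cliques and a clique $W$ of order $b$ by adding $i$ edges.
Each of them joins $W$ to a standard clique of order $a$, and no vertex of $W$
is joined to two standard cliques.\smallskip

\emph{Type $C(1,i)$.} The graph $H$ is the disjoint union of $\ell-1$ pieces,
each of which either is $K_a$, or has order $a+1$ and a triangle-free
complement. These complements have $a-i$ edges in all.\medskip

In every case $x=\binom u2+i$. We shall prove that if $D(H,\ell)=0$ and
$0<x\leq M$, then $(H,\ell)$ is of one of these types. This is enough. Indeed,
by (\ref{final}), an extremal graph $G$ has $D(\overline G,\ell)=0$ and
$0\leq x<M$. If $x=0$, then $G$ is complete $\ell$-partite by Lemma
\ref{le1}(i). Otherwise, types $A$ and $C$ give (i), and type $B$ gives (ii).

We use induction on $n$ and, for fixed $n$, downward induction on $m$. If $x=M$,
the type is $C(1,a)$, by Lemma \ref{le1}(i). So let $0<x<M$, with parameters
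$u,j,b$. If a component of $H$ is a standard clique, we remove it and apply
induction. Assume that there is no such component.\medskip

\emph{Case 1: some nonadjacent pair has $s(vv')<0$.} Since $D\geq0$, Lemma
\ref{le1}(iii) shows that $s(vv')=-1$ and that $H'=H+vv'$ has $D(H',\ell)=0$. By
induction, $H'$ is of a type with parameters $(b,j+1)$ or $(b-1,0)$. In $H'$ we
have
\begin{equation}
|N[v]\cup N[v']|=a+b. \label{tight}
\end{equation}
This excludes the parameters $(b-1,0)$, for which all components have order less
than $a+b$. If $b=1$, then types $A(1,j+1)$ and $B(1,j+1)$ are special cases of
$C(1,j+1)$. So $H'$ is of type $C$, or else $b\geq2$ and $H'$ is of type $A$ or
$B$.

In types $A$ and $C$, equality (\ref{tight}) says that $N[v]\cup N[v']$ is an
entire piece of order $a+b$. Deleting $vv'$ therefore keeps the complement of
this piece triangle-free, and $H$ is of type $A(b,j)$ or $C(1,j)$.

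Let $H'$ be of type $B$, with $b\geq2$. If $vv'$ is one of the added edges, then
$H$ is of type $B(b,j)$. The edge $vv'$ cannot lie in $W$, since then
$|N[v]\cup N[v']|\leq b+u<a+b$. If it lies in a standard clique, then by
(\ref{tight}) this clique has order $a$ and every vertex of $W$ has a neighbour
in it. Then $H'$ is also of type $A$, which has been dealt with.\medskip

\emph{Case 2: $s\geq0$ for all nonadjacent pairs.} Take a set $S$ as in Lemma
\ref{le4}. Then $j=0$ and $D(H-S,\ell-1)=0$.

In alternatives (i) and (ii), $x(H-S,\ell-1)$ equals $0$ and $M$, respectively.
So $H-S$ is a disjoint union of $\ell-1$ or $\ell-2$ standard cliques. In (i),
$H$ is of type $B(b,0)$. In (ii),
\[
p=-wz=b(a+1)=a(b+1)-(u-1),
\]
so $H$ is of type $A(b+1,u-1)$.

In alternative (iii), $x(H-S,\ell-1)=\binom{u-1}2+y$ with $1\leq y\leq u-2$. By
induction, $H-S$ is of type $A(b+1,y)$ or $B(b+1,y)$. As $q=p+u-1-y>0$, the set
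$\partial S$ is nonempty. Each of its vertices has degree $\gamma-1=b\leq a-2$
in $H-S$, and so lies in none of the standard cliques.

We claim that $H-S$ is always of type $B(b+1,y)$. Suppose that it is of type
$A$, with piece $U$ of order $a+b+1$. A vertex of $\partial S$ is nonadjacent to
exactly $a$ other vertices of $U$, and these form a clique $K$. Put
$W=U\setminus K$, and let $\nu$ be the size of a maximal matching in
$\overline H[W]$. Since $\overline H[U]$ is triangle-free,
\[
a(b+1)-y=\nb(K,W)+\nb(W)\leq a(b+1-\nu)+\nu b=a(b+1)-\nu(u-1).
\]
Hence $\nu=0$ and $W$ is a clique, which proves the claim.

Thus $\partial S\subseteq W$, and no vertex of $\partial S$ meets any of the $y$
added edges. As $y\geq1$, we get $|\partial S|\leq b<\gamma$, so $p=0$ by
(\ref{pair}). Therefore $S$ is a clique of order $a$, joined to $\partial S$ by
$u-1-y$ edges, and $H$ is of type $B(b+1,u-1)$. This completes the induction.
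\end{proof}

Our argument does not settle the Lov\'{a}sz--Simonovits conjecture for
$r$-cliques with $r\geq4$; see \cite{LiPi23} for the conjectured extremal
graphs. The obstacle is that a minimal counterexample then has small $r$-joints,
and a bound on $r$-joints does not by itself bound the number of common
neighbours of an edge. It would be interesting to know whether $G^*(n,e)$
minimizes $k_r$ for all $r$, $n$ and $e$.

\end{document}
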